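# Path-width: a constant-factor approximation in single-exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The path-width of a connectivity function is the least $k$ for which the ground set can be ordered so that every prefix has value at most $k$. It captures the pathwidth, cutwidth and linear rank-width of graphs, the path-width of matroids, and the trellis complexity of linear codes. We give a deterministic algorithm that, for any connectivity function on $n$ elements given by an oracle, runs in time $2^{O(k)}n^{O(1)}$ and either finds an ordering of width $O(k)$ or reports that the path-width exceeds $k$. Even for graphs, the fastest previous way to get a constant ratio was to solve the problem exactly, in time $2^{O(k^2)}n$.

The proof also gives an approximate min–max theorem: the path-width is always certified, up to a constant factor, by a single probability distribution on the elements.

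## 1 Introduction

A *connectivity function* on a finite set $V$ is a symmetric submodular function $f\colon 2^V\to\mathbb Z$ with $f(\emptyset)=0$. The *width* of an ordering of $V$ is the largest value of $f$ on a prefix, and the *path-width* $\mathrm{pw}(f)$ is the smallest width of an ordering. Edge cuts give the cutwidth of a graph, the cut-rank function gives its linear rank-width, and vertex boundaries of edge sets give its pathwidth up to an additive constant. For the matroid of a linear code, path-width is the logarithm of the number of states in the best trellis over all coordinate orders [9].

Exact algorithms for these parameters are expensive. The pathwidth $k$ of a graph can be computed in time $2^{O(k^2)}n$ by the method of Bodlaender and Kloks [4]; see also Fürer [6]. Jeong, Kim and Oum [8] extended the method to linear rank-width and to matroids represented over a fixed finite field, with no better dependence on $k$. The dependence on $n$ was recently improved in [5]. For general connectivity functions, Nagamochi [12] gave an $n^{O(k)}$-time algorithm, and Korhonen and Oum [11] ask for a fixed-parameter one.

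For the tree-like versions of these parameters, approximation is much cheaper. Treewidth has a 2-approximation in time $2^{O(k)}n$ [10], and Oum and Seymour [13] approximate the branch-width of a connectivity function within a constant factor in time $2^{O(k)}n^{O(1)}$.

We know of no earlier result of this kind for any of the linear parameters. For the pathwidth of graphs, polynomial time suffices for ratio $O(\log n)$, by Anand [1] improving on [2]. Groenland, Joret, Nadara and Walczak [7] turn a tree decomposition of width $t$ into a path decomposition of width $O(tk)$, which yields ratio $O(k)$ in single-exponential time. A constant ratio in polynomial time is excluded by the Small Set Expansion Hypothesis [16].

### 1.1 Algorithmic results

We prove the analogue of the Oum–Seymour theorem for path-width.

**Theorem 1.** *There are an absolute constant $C$ and a deterministic algorithm that, given an integer $k$ and oracle access to a connectivity function $f$ on $n$ elements, runs in time $2^{O(k)}n^{O(1)}$ and either outputs an ordering of width at most $Ck$ or correctly reports that $\mathrm{pw}(f)>k$.*

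**Corollary 2.** *The pathwidth, cutwidth and linear rank-width of graphs, and the path-width of matroids given by a rank oracle, have constant-factor approximations in time $2^{O(k)}n^{O(1)}$, where $k$ is the optimum. If a linear code of length $n$ has a coordinate order whose minimal trellis has at most $s$ states per level, then an order with $s^{O(1)}$ states per level can be found with $(ns)^{O(1)}$ operations.*

Our approach builds on the argument of Groenland et al. [7]. Either the pieces that are hard to order lie along a path, and can be handled one after another, or they branch, which raises the lower bound. In [7], a step of this recursion adds a whole bag to the width but only $1$ to the lower bound. We run the argument at geometrically growing *scales* $t$, so that a step adds $O(t)$ to the width and $\Omega(t)$ to the lower bound.

The main obstacle is that many pieces may share the same part of a boundary, which must not be counted again at each level. We recurse on minors of the function, and control the repeated counting by a potential that measures how far a minor is from being symmetric.

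### 1.2 Results on lower bounds

The lower bounds found by the algorithm have a simple form. Given an ordering, let $X_v$ denote the prefix that ends with $v$.

**Theorem 3.** *There is an absolute constant $\varepsilon>0$ such that every connectivity function $f$ on a nonempty set $V$ has a probability distribution $\nu$ on $V$ with*
$$\mathbb E_{v\sim\nu}\big[f(X_v)+f(X_v\setminus\{v\})\big]\ \ge\ \varepsilon\cdot\mathrm{pw}(f)$$
*for every ordering of $V$.*

Thus path-width is within a constant factor of the hardest weighted linear arrangement problem for $f$. Relaxations of linear arrangement are the lower bounds used in [1, 2].

## 2 Preliminaries

We use the fact that a submodular function can be minimized in polynomial time over all sets between two given sets, and that the largest minimizer can be found [15].

**Instances.** Let $h\colon 2^D\to\mathbb Z$ be submodular, not necessarily symmetric. For pairwise disjoint $A,B,Z\subseteq D$ put
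$$I_0(A;B\mid Z)=h(A\cup Z)+h(B\cup Z)-h(A\cup B\cup Z)-h(Z).$$
Define $I_1$ in the same way from the function $X\mapsto h(D\setminus X)$, and let $J=I_0+I_1$. We omit $Z$ when it is empty. The *order* of a set $X$ is
$$g(X)=I_0(X;D\setminus X)=I_1(X;D\setminus X).$$
This is a connectivity function, and $J(A;B)=g(A)+g(B)-g(A\cup B)$. The order of a union, intersection or difference of two sets is at most the sum of their orders. The minimal nonempty sets of order $0$ partition $D$ and are called *components*. We call $h$ an *instance* if $D\neq\emptyset$ and every singleton has order at most $2$.

Each $I\in\{I_0,I_1,J\}$ is nonnegative, is symmetric in $A$ and $B$, and obeys the chain rule
$$I(A\cup A';B\mid Z)=I(A;B\mid Z)+I(A';B\mid Z\cup A).$$
So it is *monotone*: it cannot increase when elements of $A$ or $B$ are deleted or moved to $Z$. From the definition,
$$I_1(A;B\mid Z)=I_0\big(A;B\mid D\setminus(A\cup B\cup Z)\big).\tag{1}$$
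For $i\in\{0,1\}$ and any set $M$, the chain rule and monotonicity give
$$I_i(A\cup M;B\setminus M)\le I_i(A;B)+g(M).\tag{2}$$

**Asymmetry.** Let $\Delta(X)=h(X)-h(D\setminus X)$. For $A\subseteq B$, let $\rho(A,B)$ be the maximum of $\sum_j|\Delta(Y_{j+1})-\Delta(Y_j)|$ over all chains $A\subseteq Y_0\subseteq Y_1\subseteq\dots\subseteq B$. The *asymmetry* of $h$ is $\rho(h)=\rho(\emptyset,D)$. It is used only in the analysis. If $h$ is a connectivity function, then $\rho(h)=0$ and $g=2h$.

**Arranged sets.** A set $Q\subseteq D$ is *$w$-arranged* if we have an ordering of $Q$ all of whose prefixes have order at most $w$. The *load* of an ordered partition is the largest order of a union of initial parts. The next lemma holds for every connectivity function $g$. Its proof is the uncrossing argument of Bienstock and Seymour [3].

**Lemma 4.** *Let $\emptyset=Y_0,Y_1,\dots,Y_\ell=Q$ be subsets of $Q$ of order at most $b$, and let each $Y_{i+1}\setminus Y_i$ lie in a given $w$-arranged set. Then $Q$ can be $(w+2b)$-arranged in polynomial time.*

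*Proof.* After $Y_i$ insert the sets $Y_i\cup(P\cap Y_{i+1})$, where $P$ runs through the prefixes of the arranged set. Now all orders are at most $w+2b$, and each set has at most one element outside its predecessor.

Suppose a set $A$ is not contained in its successor $B$. If $g(A\cap B)\le g(A)$, replace $A$ by $A\cap B$. Otherwise $g(A\cup B)<g(B)$, and we replace $B$ by $A\cup B$. This keeps both properties and both ends of the sequence. It also decreases the pair (total order, total size) lexicographically. So we reach a chain, which is the required ordering. ∎

## 3 Minors and robust sets

Let $Q\ne\emptyset$ and $Z$ be disjoint subsets of $D$, and let $Z'=D\setminus(Q\cup Z)$. The *minor on $Q$ with context $Z$* is the function $h_{Q,Z}(E)=h(Z\cup E)$ on subsets of $Q$. Its order function is
$$g_{Q,Z}(E)=I_0(E;Q\setminus E\mid Z)=I_1(E;Q\setminus E\mid Z').$$
The *surplus* of $X\subseteq D$ over this minor is $s(X)=g(X)-g_{Q,Z}(X\cap Q)$.

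**Lemma 5.** *Let $X\subseteq D$ and $Y=D\setminus X$.*

(a) *For $E\subseteq Q$ we have $g(E)\le g_{Q,Z}(E)+2g(Q)$.*

(b) *The surplus $s(X)$ is at least each of $I_0(X\cap Z;Y)$, $I_0(Y\cap Z;X)$, $I_1(X\cap Z';Y)$ and $I_1(Y\cap Z';X)$. In particular $s\ge0$, so minors of instances are instances.*

(c) *If $\alpha\subseteq Z$, then $J(X\cap\alpha;Y\cap\alpha)\le 4s(X)+I_1(\alpha;Q\mid Z')$. If $\alpha\subseteq Z'$, the same holds with last term $I_0(\alpha;Q\mid Z)$.*

(d) *For every $Z^*$ disjoint from $Q$ we have $\rho(h_{Q,Z})\le\rho(Z^*,Z^*\cup Q)+4g(Q)$.*

*Proof.* (a) The chain rule gives
$$g(E)=I_0(E;Z)+g_{Q,Z}(E)+I_0\big(E;Z'\mid Z\cup(Q\setminus E)\big).$$
The first and last terms are at most $g(Q)$.

(b) We have $g(X)=I_0(X\cap Z;Y)+I_0(X\setminus Z;Y\mid X\cap Z)$, and the last term is at least $g_{Q,Z}(X\cap Q)$. The other bounds follow by exchanging $X$ with $Y$, and $(I_0,Z)$ with $(I_1,Z')$.

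(c) By the same symmetry, assume $\alpha\subseteq Z$. Put $A=X\cap\alpha$ and $B=Y\cap\alpha$. By (b), $I_0(A;B)\le s(X)$. Adding $X\cap Z'$ to $A$ and $Y\cap Z'$ to $B$, and expanding by the chain rule, we get
$$I_1(A;B)\le I_1(X\cap Z';Y)+I_1(X;Y\cap Z')+I_1(A;B\mid Z')\le 2s(X)+I_1(A;B\mid Z').$$
Moreover,
$$I_1(A;B\mid Z')\le I_1(\alpha;Q\mid Z')+I_1(X\cap Z;Y\cap Z\mid Z'\cup Q).$$
By (1), the last term equals $I_0(X\cap Z;Y\cap Z)\le s(X)$.

(d) For $W$ disjoint from $Q$ and $E\subseteq Q$, we have $h(W\cup E)=h(E)-I_0(W;E)+h(W)-h(\emptyset)$. Here $I_0(W;E)$ is nondecreasing in $E$, with values in $[0,g(Q)]$. So $h(Z\cup E)-h(Z\cup(Q\setminus E))$ differs from $\Delta(Z^*\cup E)$ by a constant and four monotone terms. Each of these terms varies by at most $g(Q)$. ∎

A set $S$ is *$\kappa$-robust* if every bipartition $(E,E')$ of $S$ with $J(E;E')\le\kappa$ has a side of order at least $g(S)$. The other side then has order at most $J(E;E')$. This is a two-part variant of the titanic sets of Robertson and Seymour [14]. The test in the next proof adapts the titanicity test of Korhonen and Oum [11].

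**Lemma 6.** *Given $S$ and $\kappa>0$, in time $2^{O(g(S))}|D|^{O(1)}$ one can find an ordered partition of $S$ of load at most $4g(S)$ into parts of order at most $g(S)$, each of which is $\kappa$-robust or has order at most $2\kappa$.*

*Proof.* We first test robustness. Fix integers $p,q<g(S)$ with $p+q\le g(S)+\kappa$; we look for a bipartition with orders at most $p$ and $q$. For $T\subseteq S$ let $r(T)=\min\{g(Y):T\subseteq Y\subseteq S\}$, and let $\overline T$ be the largest minimizer.

Start with $T_1=T_2=\emptyset$. Give up if $r(T_1)>p$ or $r(T_2)>q$. If some $v\in S$ lies outside $\overline{T_1}\cup\overline{T_2}$, branch on adding it to $T_1$ or to $T_2$. Either choice increases $r(T_1)+r(T_2)$, so the depth is at most $p+q+1$. If the bipartition exists, some branch ends with $\overline{T_1}\cup\overline{T_2}=S$. Since $g(A\setminus B)+g(B\setminus A)\le g(A)+g(B)$, the overlap can be removed from one of the two sets without increasing its order.

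For the partition, we may assume $g(S)>2\kappa$. Keep a list of active parts, initially $S$ alone. While some active part is not robust, split it along a violating bipartition, and move new parts of order at most $2\kappa$ to the output. Finally, output the active parts.

New parts have smaller order than their parent, and the sum of $g-\kappa$ over the active parts never increases. So the active parts have total order at most $2g(S)$. Each union of initial parts is obtained from $S$ by removing some simultaneously active parts and at most one part of order at most $2\kappa$. Its order is therefore at most $4g(S)$. ∎

**Lemma 7.** *Let $u\ge2$, and let $\gamma\subseteq D$ satisfy $|\gamma|\ge2$ and $g(\gamma)\le u$. In polynomial time one can find $X\subseteq\gamma$ with $g(X)\le3u$ such that every subset of $X$ or of $\gamma\setminus X$ of order at most $u$ has at most $0.95|\gamma|$ elements.*

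*Proof.* Start with $X=\gamma$ and repeat the following while $|X|>2|\gamma|/3$. If $g(X)\le2u$, delete an element of $X$. Otherwise minimize $g(Y)+20u|X\setminus Y|/|\gamma|$ over $Y\subseteq X$. If the minimum is at most $2u$, replace $X$ by a minimizer; if not, stop. Throughout, $g(X)\le 2u+2\le 3u$.

If we stop early, then $|\gamma\setminus X|<|\gamma|/3$, and every $Y\subseteq X$ of order at most $u$ has $|X\setminus Y|>|\gamma|/20$. Otherwise $|\gamma|/6<|X|\le2|\gamma|/3$ at the end, because a step removes at most $|\gamma|/2$ elements. ∎

## 4 Certificates and scales

We fix constants, with no attempt at optimization:
$$R=10^4,\quad m=100R^2,\quad d=24mR^2,\quad N=(2d+1)(2m)^2,\quad K=50RN^2.$$
The *scales* are the numbers $t=R^i/2$ for $i\ge0$. At scale $t$ we write
$$u=Rt,\qquad \theta=\frac t{1000},\qquad \sigma=\frac tR,\qquad \tau=\frac{\sigma}{6m},\qquad \eta=\frac{\tau}{32N}.$$
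So $u$ is the next scale and $d=4u/\tau$. The numbers $c=\eta/(9u)$ and $\delta=cR/K$ do not depend on $t$.

**Definition 8.** An *$a$-certificate* for an instance $h$ is a probability distribution $\nu$ on $D$ such that every ordering of $D$ satisfies $\mathbb E_{v\sim\nu}\,g(X_v)\ge\delta a-c\rho(h)$.

Theorems 1 and 3 both follow from the next statement, which is proved in Section 6.

**Theorem 9.** *Given an instance $h$ and an integer $a$, in time $2^{O(\max(a,0))}|D|^{O(1)}$ one can either $a$-arrange $D$ or find an $a$-certificate.*

The algorithm is recursive. For $a<0$ it returns the uniform distribution, which is a certificate. For $a\ge0$ and $g\equiv0$ it returns any ordering. Until Section 6, fix $h$ and $a\ge K/2$, and assume that the algorithm is correct for all smaller targets.

A *test* at scale $t$ is a recursive call with target $a-Kt$ on a minor $h_{Q,Z}$. Every set that we test will satisfy $g(Q)\le2u$. The context is *full* if $Z=D\setminus Q$. If the call returns an ordering, the test *succeeds*. By Lemma 5(a), $Q$ is then $w$-arranged for
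$$w=a-Kt+4u.$$

A *mixture* is an average of certificates returned by failed tests. We regard it as a random experiment that picks a test $(Q,Z)$ and then an element $v\in Q$. Fix an ordering of $D$ and apply each certificate to the ordering induced on its set $Q$. Since $\delta Kt=cu$, we obtain
$$\mathbb E\,g(X_v)\ \ge\ \delta a-cu-c\,\mathbb E\,\rho(h_{Q,Z})+\mathbb E\,s(X_v).\tag{3}$$
Lemma 5(d) gives $\rho(h_{Q,Z})\le\rho(h)+8u$, and $9cu=\eta$. Hence
$$\mathbb E\,s(X_v)\ge\eta\quad\Longrightarrow\quad \mathbb E\,g(X_v)\ge\delta a-c\rho(h).\tag{4}$$

The next lemma either confines all the difficulty to a set of small order, or finds a mixture that avoids all such sets.

**Lemma 10.** *Let $P_1,\dots,P_\ell$ be disjoint subsets of a set $S$, and let $b>0$. Let the contexts be either all full, or all equal to a set disjoint from every $P_i$. Using at most $b+1$ rounds, each of which tests the nonempty sets $P_i\setminus F$ for one $F\subseteq S$ with $g(F)\le b$, one can find*

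(i) *such a set $F$ for which all tests succeed, or*

(ii) *a mixture $\nu$ with $\nu(X)\le 2g(X)/b$ for all $X\subseteq S$.*

*Proof.* We maintain a sum $\mu$ of certificates, initially $0$, such that $g(X)\ge\mu(X)/2$ for all $X\subseteq S$. In each round, let $F$ be the largest minimizer of $g-\mu$ over subsets of $S$. Then $g(F)\le\mu(S)$. If some test fails, add its certificate $\nu'$ to $\mu$.

As $\nu'(F)=0$, the invariant persists for $X\subseteq F$. For any other $X$, the integer $g(X\cup F)-g(F)$ exceeds $\mu(X\setminus F)$, so it is at least $(\mu(X\setminus F)+1)/2$. By submodularity,
$$g(X)\ge g(X\cap F)+g(X\cup F)-g(F)\ge(\mu(X)+1)/2,$$
and the invariant persists again. After $\lfloor b\rfloor+1$ failed rounds, return $\mu/\mu(S)$. ∎

## 5 Arranging a robust set

This section is devoted to the following lemma.

**Lemma 11.** *Let $t$ be a scale, and let $P$ be a proper subset of a component with $g(P)\le4t$. One can find either an $a$-certificate, or an ordered partition of $P$ of load at most $17t$ in which each part has order at most $t$ or is $(a-Kt/2)$-arranged.*

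The proof is by downward induction on $t$; the next scale is used only when $a\ge Kt$. We stop as soon as an $a$-certificate for $h$ is found.

Apply Lemma 6 to $P$ with $\kappa=t/100$, and let $S$ be a part of order greater than $t$. Then $S$ is $(t/100)$-robust and $g(S)\le 4t$. It suffices to find $F\subseteq S$ with $g(F)\le t$ such that $S\setminus F$ is $(a-Kt/2)$-arranged. We then replace each such part $S$ by $F$ and $S\setminus F$.

**Thin sets.** A subset of $S$ is *thin* if it has order at most $\theta$.

**Claim 12.** *Let $t>1/2$. Apply Lemma 10, with $b=t$ and full contexts, to sets that have order at most $u+\theta$ and each lie in a thin set. If it returns a mixture $\nu$, then $\nu$ is an $a$-certificate.*

*Proof.* Fix an ordering. Every element has mass at most $4/t<0.001$, so $1/4\le\nu(X_v)\le3/4$ with probability at least $1/3$. Consider such an outcome $(Q,v)$. Take a thin set $T\supseteq Q$ and put $X'=X_v\setminus T$.

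Since $\nu(T)\le0.002$, both $X'\cap S$ and $S\setminus X'$ have mass at least $1/5$, and hence order at least $t/10$. Robustness of $S$ gives $2g(X')\ge J(X'\cap S;S\setminus X')>t/100$. By Lemma 5(b) and (2),
$$s(X_v)\ge I_0\big(X';D\setminus(X'\cup T)\big)\ge g(X')-\theta\ge t/250.$$
So $\mathbb E\,s(X_v)\ge t/750\ge\eta$, and (4) applies. ∎

Suppose that $a<Kt$, so that $t>1/2$. Singletons are then thin, and we apply Claim 12 to all singletons of $S$. Every test fails, because its target is negative. Outcome (i) would force $F=S$, which is impossible as $g(S)>t$. So we obtain a certificate. From now on, assume $a\ge Kt$.

**The tree.** We build a rooted ordered tree of subsets of $S$, in which the children of a node partition it. Some nodes are *examined*, starting with the root $S$. Every examined node is $\sigma$-robust and has order at most $u$. For a node $\gamma$, let $Z_\gamma$ be the union of the left siblings of $\gamma$ and of its ancestors. If $\alpha$ lies to the left of $\gamma$, then $Z_\alpha\cup\alpha\subseteq Z_\gamma$.

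To examine $\gamma$, apply Lemma 10 to the single set $\gamma\subseteq S$ with $b=\theta$, once with context $Z_\gamma$ and once with full contexts. If either run has outcome (i), call its set $F_\gamma$ and make $\gamma$ a leaf. Otherwise $\gamma$ is *deep*. It then has two mixtures $\nu_\gamma$ and $\nu'_\gamma$, respectively, which are supported on $\gamma$ and satisfy
$$\nu_\gamma(X),\ \nu'_\gamma(X)\ \le\ 2g(X)/\theta\qquad\text{for all }X\subseteq S.\tag{5}$$

A deep node $\gamma$ has at least two elements, since tests of singletons succeed. Split it by Lemma 7, and apply Lemma 11 at scale $u$ to both halves. Each arranged part $\lambda$ becomes a leaf with $F_\lambda=\emptyset$. Partition every other part by Lemma 6 with $\kappa=\sigma$. The resulting parts $\lambda$ of order at most $2\sigma$ become leaves with $F_\lambda=\lambda$, and the rest are examined.

All these sets are the children of $\gamma$. Their load is at most $3u+17u+4u=24u$, and each examined child has at most $0.95|\gamma|$ elements.

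For every leaf $\lambda$, the set $F_\lambda$ is thin and $\lambda\setminus F_\lambda$ is $w$-arranged. Moreover, $g(\lambda)\le u$ whenever $F_\lambda\neq\emptyset$. If $t=1/2$, thin sets are empty and we put $F=\emptyset$. Otherwise we apply Claim 12 to the sets $\lambda\cap F_\lambda$. Unless this gives a certificate, it gives $F\subseteq S$ with $g(F)\le t$ such that every $(\lambda\cap F_\lambda)\setminus F$ is $w$-arranged. Concatenating two orderings, we conclude that
$$\text{for every leaf }\lambda,\text{ the set }\lambda\setminus F\text{ lies in a }(w+2u)\text{-arranged set.}\tag{6}$$

It remains to combine the leaves. If the root is a leaf, Lemma 4 finishes the proof, so assume it is deep.

**Anchors.** An *anchor* is a deep node with no deep child. Anchors are pairwise disjoint, and every deep node contains one. By (5), no subset of $S$ of order at most $2\sigma$ contains an anchor. Robustness of $S$ then implies that
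$$\text{no set of order at most }\sigma\text{ contains one anchor and is disjoint from another.}\tag{7}$$

A *cut at* an anchor $\gamma$ is a bipartition $(A,B)$ of $D\setminus\gamma$ with $J(A;B)\le\sigma$. Since $J(A;B)=g(A)+g(B)-g(\gamma)$, both sides have order at most $2u$. The cut is *clean* if every deep node disjoint from $\gamma$ lies in $A$ or in $B$.

**Claim 13.** *Every cut at $\gamma$ can be made clean without moving any anchor that lies entirely on one side.*

*Proof.* Consider in turn each maximal deep node $\beta$ disjoint from $\gamma$. As $J(A\cap\beta;B\cap\beta)\le\sigma$, we may assume that $g(A\cap\beta)\ge g(\beta)$ and $g(B\cap\beta)\le\sigma$. So $B\cap\beta$ contains no anchor. Move it to $A$. By submodularity, neither $g(A)$ nor $g(A\cup\gamma)=g(B)$ increases. ∎

Fix an anchor $\alpha_0$. For two other anchors, write $\alpha\prec\gamma$ if some cut $(A,B)$ at $\gamma$ has $\alpha_0\subseteq A$ and $\alpha\subseteq B$. This is decided by minimizing the submodular function $g(B)+g(B\cup\gamma)$. If the cut is clean, we call $B$ a *witness at $\gamma$*.

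**Claim 14.** *If $B$ is a witness at $\gamma$, $\beta\subseteq B$ and $\alpha\prec\beta$, then $\alpha\subseteq B$. In particular, $\prec$ is a strict partial order.*

*Proof.* Let $(A,B)$ be the clean cut at $\gamma$, and take a clean cut at $\beta$ that separates $\alpha_0$ from $\alpha$. Call its sides $M$ and $M'$, where $\gamma\subseteq M'$. The complement of $Y=A\cap M$ is $B\cup M'$. Using $\beta\subseteq B$ and then (1), we get
$$2g(Y)=J(Y;B)+J(Y;M'\setminus B\mid B)\le J(A;B)+J(M;M'\mid\beta)=J(A;B)+J(M;M')\le2\sigma.$$
Since $Y$ is disjoint from $\beta$, it contains no anchor, by (7). As $\alpha_0\subseteq A$, this forces $\alpha_0\subseteq M'$. So $\alpha\subseteq M$, which gives $\alpha\ne\gamma$ and $\alpha\not\subseteq A$. Hence $\alpha\subseteq B$. ∎

The next two claims complete the proof of Lemma 11.

**Claim 15.** *If $\prec$ has no antichain of size $N$, then $S\setminus F$ can be $(a-Kt/2)$-arranged.*

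*Proof.* Let $\alpha_1,\dots,\alpha_\ell$ be a linear extension of $\prec$, smallest first. For each maximal element $\gamma$ of $\{\alpha_1,\dots,\alpha_i\}$, take the set $\gamma$. For each maximal element $\alpha$ of $\{\alpha:\alpha\prec\gamma\}$, take also one witness at $\gamma$ containing $\alpha$. Let $U_i$ be the union of all these sets, intersected with $S$.

By Claim 14, $U_i$ contains $\alpha_1,\dots,\alpha_i$ and is disjoint from all other anchors. Also $g(U_i)\le Nu+2N^2u+4t\le3N^2u$. Put $U_0=\emptyset$, $U_{\ell+1}=S$ and $\alpha_{\ell+1}=\alpha_0$.

To pass from $U_i$ to $U_{i+1}$, mark $\alpha_{i+1}$ and the anchors $\gamma$ used to define these two sets. Fewer than $2N$ anchors are marked. Consider a deep node that contains no marked anchor. It is split by neither set, because the cuts are clean. It also contains an anchor on which the two sets agree. So it is disjoint from $U_{i+1}\setminus U_i$.

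Let $W=S$. Visit from the top down the nodes that contain a marked anchor. At each of them, delete from $W$ the children that contain no marked anchor, one at a time from left to right. At every moment, $W$ is the union of fewer than $2N$ deep nodes and a final segment of the children of one node. So $g(W)\le(2N+25)u$. At the end, $W=\emptyset$.

Read these sets $W$ in reverse, and form $(U_i\cup(U_{i+1}\cap W))\setminus F$. Each such set has order at most $10N^2u$, and adds to its predecessor only elements of one leaf. Concatenating over $i=0,\dots,\ell$ gives a sequence from $\emptyset$ to $S\setminus F$ with the same properties. By (6) and Lemma 4, $S\setminus F$ can be arranged with bound $w+2u+20N^2u\le a-Kt/2$. ∎

This construction either succeeds or exhibits an antichain of size $N$.

**Claim 16.** *Let $\mathcal A$ be an antichain of size $N$. The average of the $2N$ mixtures $\nu_\gamma,\nu'_\gamma$, for $\gamma\in\mathcal A$, is an $a$-certificate.*

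*Proof.* We have $\sum_{\gamma\in\mathcal A}\rho(Z_\gamma,Z_\gamma\cup\gamma)\le\rho(h)$. So Lemma 5(d) gives $\mathbb E\,\rho(h_{Q,Z})\le\rho(h)/2+8u$. If $\rho(h)\ge18u$, the claim follows from (3). By (4), it therefore suffices to show that an ordering with $\mathbb E\,s(X_v)<\eta$ forces $\rho(h)\ge18u$. Fix such an ordering.

For $\gamma\in\mathcal A$, let $\gamma^-$ and $\gamma^+$ be the longest prefix and the longest suffix of $\gamma$ that have order at most $\tau$. By (5), the rest of $\gamma$ has mass at least $1/2$ in both mixtures. The *window* of $\gamma$ is the shortest interval of the ordering that contains this rest.

Each of the $2N$ mixtures has expected surplus below $2N\eta=\tau/16$. By Markov's inequality, $\nu_\gamma$ has an outcome $(Q_\gamma,x_\gamma)$ with $x_\gamma$ in the window and surplus at most $\tau/8$. Choose an element $y_\gamma$ from $\nu'_\gamma$ in the same way.

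*Step 1: separating the windows.* Suppose that $x_\gamma$ lies in the window of another anchor $\alpha\in\mathcal A$, and let $X=X_{x_\gamma}$. Both $X\cap\alpha$ and $\alpha\setminus X$ have order above $\tau$. So $J(X\cap\alpha;\alpha\setminus X)>\tau$ by robustness of $\alpha$. By Lemma 5(c), the relevant one of the following differences exceeds $\tau/2$:
$$I_1(\alpha;D\setminus Z_\gamma)-I_1\big(\alpha;D\setminus(Z_\gamma\cup Q_\gamma)\big)\quad\text{if }\alpha\text{ is left of }\gamma,$$
$$I_0(\alpha;Z_\gamma\cup Q_\gamma)-I_0(\alpha;Z_\gamma)\quad\text{if }\alpha\text{ is right of }\gamma.$$
The sets $Z_\gamma\subseteq Z_\gamma\cup Q_\gamma$, listed from left to right, form a chain. So for fixed $\alpha$, the differences of each kind sum to at most $g(\alpha)\le u$. Hence the window of $\alpha$ contains at most $4u/\tau=d$ other elements $x_\gamma$.

A digraph of maximum outdegree $d$ is $(2d+1)$-colourable. So there are $(2m)^2$ anchors in $\mathcal A$ none of whose windows contains the element $x_\gamma$ of another. By the Erdős–Szekeres theorem, we can choose among them $\beta_1,\gamma_1,\dots,\beta_m,\gamma_m$, listed in the order of their elements $x$, that run from left to right or from right to left in the tree. The windows of $\gamma_1,\dots,\gamma_{j-1}$ precede $x_{\beta_j}$, and those of $\gamma_j,\dots,\gamma_m$ follow it.

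*Step 2: two chains.* For $2\le j\le m-1$ define
$$G_j=\gamma_1\cup\dots\cup\gamma_{j-1},\qquad A_j=(X_{y_{\gamma_j}}\cup G_j)\setminus(\gamma_j\cup\dots\cup\gamma_m),\qquad B_j=D\setminus(A_j\cup\gamma_j).$$

Let $X=X_{x_{\beta_j}}$. One of $G_j$ and $\gamma_j$ lies to the right of $\beta_j$, and so avoids $Z_{\beta_j}\cup Q_{\beta_j}$. Lemma 5(b) gives $I_1(X\cap G_j;\gamma_j\setminus X)\le\tau/8$. Add $\gamma_1^+,\dots,\gamma_{j-1}^+$ to the first argument and $\gamma_j^-$ to the second. By (2),
$$I_1(G_j;\gamma_j)\le m\tau.\tag{8}$$

Now let $X=X_{y_{\gamma_j}}$. The test for $y_{\gamma_j}$ had full context, so Lemma 5(b) gives $I_0\big(X\setminus\gamma_j;D\setminus(X\cup\gamma_j)\big)\le\tau/8$. Move $\gamma_i^+$ to the first side for $i<j$, and $\gamma_i^-$ to the second side for $i>j$. By (2),
$$I_0(A_j;B_j)\le m\tau.\tag{9}$$

On the other hand,
$$J(A_j;B_j)>\sigma.\tag{10}$$
Otherwise $(A_j,B_j)$ would be a cut at $\gamma_j$ separating $\gamma_{j-1}$ from $\gamma_{j+1}$. After cleaning it, one of these two anchors would lie opposite $\alpha_0$ and so be $\prec\gamma_j$. This is impossible in an antichain.

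*Step 3: the asymmetry is large.* For disjoint $A$ and $B$ we have
$$(I_0-I_1)(A;B)=\Delta(A)+\Delta(B)-\Delta(A\cup B)-\Delta(\emptyset).$$
Also $\Delta(D\setminus X)=-\Delta(X)$. Therefore
$$(I_1-I_0)(A_j;B_j)+(I_0-I_1)(G_j;\gamma_j)=\big[\Delta(A_j\cup\gamma_j)-\Delta(A_j)\big]-\big[\Delta(G_j\cup\gamma_j)-\Delta(G_j)\big].$$
By (8)–(10), the left side is at least $\sigma-3m\tau=\sigma/2$. Since $A_j\cup\gamma_j\subseteq A_{j+1}$ and $G_j\cup\gamma_j=G_{j+1}$, the right sides sum to at most $2\rho(h)$. Thus $\rho(h)\ge(m-2)\sigma/4\ge18u$. ∎

## 6 An algorithm for approximating path-width

*Proof of Theorem 9.* We may assume that $a\ge0$ and $g\not\equiv0$.

If $a<K/2$, return the uniform distribution on a component with at least two elements. The prefix $X_v$ splits this component unless $v$ is its last element. So $\mathbb E\,g(X_v)\ge1/2\ge\delta a$.

If $a\ge K/2$, choose an element $v$ in each component $H$, and apply Lemma 11 to $H\setminus\{v\}$ with $t=1/2$. Suppose that no certificate is found. No nonempty part has order at most $1/2$, so all parts are $(a-K/4)$-arranged. By Lemma 4, $H\setminus\{v\}$ can be arranged with bound $a-K/4+17\le a$. Append $v$ and concatenate the components.

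For the running time, let $n=|D|$ and consider one call. In the tree of a set $S$, the examined nodes at depth $j$ are disjoint and have at most $0.95^j|S|$ elements each. So the squared sizes of all examined nodes sum to at most $20|S|^2$. By induction, the sets $S$ treated at scale $t_i=R^i/2$ have total squared size at most $20^in^2$. By Lemma 10, the sets tested at that scale have total squared size at most $41(t_i+1)20^in^2$.

We claim that the whole recursion makes at most $2^{a+1}n^2$ calls with nonnegative target. Indeed, by induction on $a$, their number is at most
$$1+\sum_{i\ge0}41(t_i+1)20^i\cdot 2^{a-Kt_i+1}n^2\ \le\ 2^{a+1}n^2.$$

A single call uses only scales $t=O(a)$. It performs polynomially many submodular minimizations, calls with negative target, and applications of Lemma 6 to sets of order $O(a)$. All distributions arise from uniform ones by $O(a)$ rounds of averaging $O(a)$ terms, so their bit sizes are polynomial. The total time is $2^{O(a)}n^{O(1)}$. ∎

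*Proof of Theorems 1 and 3.* Elements with $f(\{v\})=0$ do not affect $f$. We discard them and assume that some remain. Replace each $v$ by $f(\{v\})$ copies, and write $Y^*$ for the set of copies of the elements of $Y\subseteq V$. Define
$$f^*(X)=\min_{Y\subseteq V}\big(f(Y)+|X\triangle Y^*|\big).$$
This is a partial minimum of a function that is jointly submodular in $(X,Y)$, so it is submodular and can be evaluated by submodular minimization. It is symmetric, vanishes on $\emptyset$, and equals $1$ on singletons. So $h=f^*$ is an instance with $g=2f^*$ and $\rho(h)=0$.

Expand an ordering of $V$ by listing the copies of each element consecutively. A prefix ending in a copy of $v$ has $f^*$-value at most
$$f(X_v)+f(\{v\})\le2\big(f(X_v)+f(X_v\setminus\{v\})\big).\tag{11}$$
Hence $\mathrm{pw}(f^*)\le4\,\mathrm{pw}(f)$.

Conversely, take an ordering of $f^*$-width $p$. Let $\emptyset=Y_0,Y_1,\dots,Y_\ell=V$ be minimizers for its prefixes. Then $f(Y_i)\le p$, and the values $f(\{v\})$ over $v\in Y_i\triangle Y_{i+1}$ sum to at most $2p+1$. Lemma 4, applied to $f$, gives an ordering of $V$ of width at most $4p+1$.

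For Theorem 1, reject if some $f(\{v\})$ exceeds $2k$. Otherwise there are at most $2kn$ copies, and we apply Theorem 9 with $a=\lceil(8k+1)/\delta\rceil$. A certificate shows that $\mathrm{pw}(f^*)>4k$, and hence $\mathrm{pw}(f)>k$. An arrangement yields an ordering of $V$ of width at most $2a+1=O(k)$.

For Theorem 3, take $a=2\,\mathrm{pw}(f^*)-1\ge\mathrm{pw}(f)/5$. No $a$-arrangement exists, so Theorem 9 returns a certificate. Map each copy to its original element. By (11), the resulting distribution satisfies the theorem with $\varepsilon=\delta/20$. ∎

*Proof of Corollary 2.* Run Theorem 1 for $k=0,1,2,\dots$ on the edge-cut function, the cut-rank function, or the matroid connectivity function. For a code over $\mathbb F_q$, an ordering of width $p$ of its matroid has a minimal trellis whose largest level has $q^p$ states [9].

For pathwidth, let $f(X)$ count the vertices incident both with an edge in $X$ and with an edge outside $X$. Listing the edges bag by bag shows that $\mathrm{pw}(f)$ exceeds the pathwidth by at most $1$. Conversely, take an edge ordering of width $p$. For each edge, form a bag from its two ends and the vertices counted for the preceding prefix. Adding singleton bags for isolated vertices gives a path decomposition of width at most $p+1$. ∎

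## 7 Conclusions

We have shown that the path-width of every connectivity function, like its branch-width, can be approximated within a constant factor in single-exponential time. The algorithm also finds a distribution that certifies the lower bound on average.

Our constant $C$ is astronomically large, and we do not know whether a small ratio is attainable in the same time. The algorithm does not compute path-width exactly, so it does not answer the question of Korhonen and Oum [11]. Finally, the proof needs the input function to have zero asymmetry. It would be interesting to obtain a similar approximation for arbitrary submodular functions, and in particular for directed pathwidth.

## References

1. A. Anand. Greedy region growing: improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237, 2026.
2. N. Bansal, D. Katzelnick, R. Schwartz. On approximating cutwidth and pathwidth. *FOCS*, 2024.
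3. D. Bienstock, P. Seymour. Monotonicity in graph searching. *J. Algorithms* 12, 1991.
4. H. L. Bodlaender, T. Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. *J. Algorithms* 21, 1996.
5. M. Choi, T. Korhonen, S. Oum. Branch-width of represented matroids in matrix multiplication time. arXiv:2605.14428, 2026.
6. M. Fürer. Faster computation of path-width. *IWOCA*, 2016.
7. C. Groenland, G. Joret, W. Nadara, B. Walczak. Approximating pathwidth for graphs of small treewidth. arXiv:2008.00779.
8. J. Jeong, E. J. Kim, S. Oum. The "art of trellis decoding" is fixed-parameter tractable. *IEEE Trans. Inf. Theory* 63, 2017.
9. N. Kashyap. Matroid pathwidth and code trellis complexity. *SIAM J. Discrete Math.* 22, 2008.
10. T. Korhonen. A single-exponential time 2-approximation algorithm for treewidth. *FOCS*, 2021.
11. T. Korhonen, S. Oum. Branch-width of connectivity functions is fixed-parameter tractable. arXiv:2601.04756, 2026.
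12. H. Nagamochi. Linear layouts in submodular systems. *ISAAC*, 2012.
13. S. Oum, P. Seymour. Approximating clique-width and branch-width. *J. Combin. Theory Ser. B* 96, 2006.
14. N. Robertson, P. D. Seymour. Graph minors. X. Obstructions to tree-decomposition. *J. Combin. Theory Ser. B* 52, 1991.
15. A. Schrijver. A combinatorial algorithm minimizing submodular functions in strongly polynomial time. *J. Combin. Theory Ser. B* 80, 2000.
16. Y. Wu, P. Austrin, T. Pitassi, D. Liu. Inapproximability of treewidth, one-shot pebbling, and related layout problems. *J. Artificial Intelligence Res.* 49, 2014.
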